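\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\def\O{\Omega}\def\p{\partial}\def\n{\nabla}
\def\<{\langle}\def\>{\rangle}
\def\div{\operatorname{div}}\def\tr{\operatorname{tr}}\def\sym{\operatorname{sym}}
\def\cE{\mathcal E}\def\cI{\mathcal I}\def\cJ{\mathcal J}\def\cP{\mathcal P}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Alexandrov's theorem in hyperbolic spaces]{Alexandrov's theorem in quaternionic and Cayley hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed, connected, embedded hypersurface of constant mean curvature in a quaternionic hyperbolic space of any dimension, or in the Cayley hyperbolic plane, is a geodesic sphere. Nothing is assumed about convexity, stability, topology or the value of the mean curvature. The proof combines a weighted Pohozaev-type identity with a quasilinear boundary value problem.
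\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Alexandrov's soap bubble theorem \cite{Al} says that round spheres are the only closed, connected, embedded hypersurfaces of constant mean curvature (CMC) in Euclidean space. His reflection method also works in real hyperbolic space, and Serrin \cite{Se} adapted it to overdetermined boundary value problems.

Weinberger \cite{We} and Reilly \cite{Re} reproved the theorems of Serrin and Alexandrov by integral identities, and it is the integral method which survives when reflections are not available. Montiel-Ros \cite{MR}, Brendle \cite{Br} and Qiu-Xia \cite{QX} developed it for space forms and warped products. Guo-Xia \cite{GX} used it for a partially overdetermined problem in a half ball, by integrating a $P$-function and a Pohozaev identity against a positive weight. These arguments depend on a conformal Killing vector field, and they end by showing that the boundary is umbilical.

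The remaining rank one symmetric spaces of noncompact type are the complex and quaternionic hyperbolic spaces $\mathbb CH^n$, $\mathbb HH^n$, $n\ge2$, and the Cayley hyperbolic plane $\mathbb OH^2$. Their geodesic spheres have constant mean curvature. However, these spaces have no reflections in hypersurfaces and no umbilical hypersurfaces, and all their conformal vector fields are Killing. Whether Alexandrov's theorem holds in them is a well-known question, see Wang \cite{Wa} and Problem (6) in the survey \cite{DDS}. We answer it for the quaternionic and Cayley spaces.

\begin{theorem}\label{main}
Let $M$ be $\mathbb HH^n$, $n\ge2$, or $\mathbb OH^2$. Let $\Sigma\subset M$ be a smooth, closed, connected, embedded hypersurface of constant mean curvature. Then $\Sigma$ is a geodesic sphere.
\end{theorem}

Thus geodesic balls are the only smooth bounded connected domains in $M$ which are stationary for the perimeter under a volume constraint.

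The closest earlier results that we know of need an additional hypothesis. Miquel \cite{Mi} and Wang \cite{Wa} treated Hopf hypersurfaces in complex space forms. Bettiol-Lauret-Piccione \cite{BLP} proved that geodesic spheres in the noncompact rank one spaces are stable and locally rigid. The recent preprint of Kalaj \cite{Ka} on the Gromov-Ros conjecture concerns minimizers of the perimeter in these spaces, whereas Theorem \ref{main} concerns arbitrary critical points. We do not treat $\mathbb CH^n$: our identity holds there too, but our estimates use the larger dimension of the quaternionic and Cayley lines.

We follow the scheme of \cite{GX}: we solve a boundary value problem in the enclosed domain and show that the weighted integral of a nonnegative quantity vanishes. The weight is built from a Busemann function. In place of a conformal field we use a vector field which depends on the gradient of the solution, and which is a corrected Killing field when the domain is any geodesic ball. Fields of a similar kind occur in the identity of Jerison-Lee \cite{JL} on the Heisenberg group. The torsion equation is replaced by a quasilinear equation, chosen to remove an indefinite product of traces from the identity.

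In Section 2 we construct the vector field. In Section 3 we derive the identity, and in Section 4 we prove that its integrand has a sign. In Section 5 we solve the boundary value problem and prove Theorem \ref{main}.

\section{A vector field adapted to geodesic balls}

Write $M=\mathbb FH^n$, $N=\dim M$ and $k=\dim_{\mathbb R}\mathbb F-1$. Then $k\in\{3,7\}$ and $N\ge2k+2$. We normalize the curvature to lie in $[-4,-1]$, and refer to \cite[\S19]{Mo} for the geometry of $M$. We write $y\odot z=\sym(y\otimes z)$, and regard $\n X$ as the map $e\mapsto\n_eX$.

The Jacobi operator of a vector $v$ is $-(|v|^2I-v\otimes v+3J_v)$. Here $J_v+v\otimes v$ is $|v|^2$ times the orthogonal projection onto the $\mathbb F$-line through $v$. In particular $J_vv=0$, $\tr J_v=k|v|^2$ and ${\rm Ric}=-(N-1+3k)$. The map $v\mapsto J_v$ is quadratic and parallel. Let $J_{v,y}$ be its polarization, and put $J(S)=\sum S_{ij}J_{e_i,e_j}$ for symmetric $S$. We have
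\begin{equation}\label{J}
\begin{gathered}
\<J(S)v,y\>=\<J_{v,y},S\>,\qquad J_{v,y}e+J_{y,e}v+J_{e,v}y=0,\\
J_{v,y}=-v\odot y\quad\text{for }y\in\operatorname{im}J_v.
\end{gathered}
\end{equation}
The last formula holds because such a $y$ lies in the $\mathbb F$-line through $v$ and is orthogonal to $v$.

The isotropy group can move any two vectors of $T_pM=\mathbb F^n$ into $\mathbb C^n$. For $y\in\mathbb C^n$, the $\mathbb F$-line through $y$ is $y\mathbb F$; for the octonions this uses the fact that two elements generate an associative algebra. Hence
\begin{equation}\label{model}
J_y=\sum_{l=1}^kI_ly\otimes I_ly,\qquad J_y+y\otimes y=yy^*\qquad(y\in\mathbb C^n),
\end{equation}
where the $I_l$ are the right multiplications by the imaginary units, $I_1$ being that by $i$, and the complex matrix $yy^*$ acts on the left.

Fix a Busemann function $B$, and put $\psi=\n B$ and $f=e^{2B}$. Then $|\psi|=1$ and $\n\psi=I+J_\psi-\psi\otimes\psi$. For a function $u$ we set
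\begin{gather*}
v=\n u,\quad q=|v|,\quad s=q^2,\quad a=\<v,\psi\>,\quad h=v-\psi,\quad S=\n^2u-I-J_v+v\otimes v,\\
R=J_v\psi,\qquad R^*=J_\psi v,\qquad U=(1-a)h+R^*-2R,\qquad V=\<U,v\>.
\end{gather*}
The tensor $S$ vanishes for $u=\log\cosh d(o,\cdot)+\text{const}$, whatever the center $o$. The derivative of an expression in $(p,u,v)$ is affine in $S$. We denote by $\n^0$ the part which does not contain $S$.

\begin{prop}\label{field}
Let $\hat f=e^{2u}f$. Then $J_vU=-(1+2s)R$ and
\begin{align}
\sym\n^0(\hat fR)=-\sym\n^0(\hat fU)&=\hat f\,(J_{v,U}-3v\odot R),\label{f1}\\
\n^0_v(\hat fU)&=\hat f\,(sU-Vv-(5-2s)R),\label{f2}\\
\sym\p_vR=-J_{v,\psi},\qquad \sym\p_vU&=(1-a)I-h\odot\psi+J_\psi+2J_{v,\psi}.\label{f3}
\end{align}
In particular $\hat f(U+R)$ is a Killing field if $S\equiv0$.
\end{prop}

\begin{proof}
Take $v,\psi\in\mathbb C^n$ and let $\beta_0=\<I_1v,\psi\>$. By \eqref{model},
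\begin{equation}\label{RR}
R=\beta_0I_1v,\quad R^*=-\beta_0I_1\psi,\quad J_vR^*=-aR,\quad V=(1-a)(s-a)+\beta_0^2.
\end{equation}
This gives $J_vU$, and \eqref{f3} follows from \eqref{J}. Next, $\n^0a=(1-a)(v+\psi)+R+R^*$ and, by \eqref{J},
$$\hat f^{-1}\n^0_e(\hat fR)=2J_{v,e}\psi+(1-a)J_ve+J_vJ_\psi e-\<R,e\>v+\<\psi,e\>R.$$
The formula for $R^*$ is obtained by exchanging $v$ and $\psi$. Therefore
$$\begin{array}{c|c|c}
W&\hat f^{-1}\sym\n^0(\hat fW)&\hat f^{-1}\n_v^0(\hat fW)\\ \hline
R&-J_{v,\psi}+(1-a)J_v+\sym(J_vJ_\psi)-R\odot h&2R\\
R^*&-J_{v,\psi}+(1-a)J_\psi+\sym(J_vJ_\psi)+R^*\odot h&(1+s-a)R^*-R-\beta_0^2\psi\\
(1-a)h&(1-a)(J_v-J_\psi)-(R+R^*)\odot h&(1-a)(av-s\psi-R^*)-\beta_0^2h
\end{array}$$
This proves \eqref{f2} and the first equality in \eqref{f1}. The polarization of $y\mapsto yy^*$ at the pair $(v,\psi\psi^*v)$ is $\sym(vv^*\psi\psi^*)$. By \eqref{model}, this says
$J_{v,R^*}+aJ_{v,\psi}=\sym(J_vJ_\psi)+R\odot\psi$.
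Inserting it in the first row and using $J_{v,R}=-v\odot R$, we get the second equality in \eqref{f1}.
\end{proof}

\section{A weighted Pohozaev-type identity}

Let $\Sigma$ be as in Theorem \ref{main}, let $\O$ be the bounded domain which it encloses, and let $\mathbf n$ be the outward unit normal. Let $H$ be the sum of the principal curvatures. A geodesic sphere of radius $\rho$ has mean curvature $(N-1)\coth\rho+k\tanh\rho$. Touching $\Sigma$ by an enclosing sphere gives $H>N-1+k$, so
\begin{equation}\label{H}
tH=N-1+kt^2\quad\text{for some }t\in(0,1).
\end{equation}

We need several functions of $(u,s)\in(-\infty,0)\times[0,\infty)$. For such a function $\varphi$, put
$$\varphi'=2\p_s\varphi,\qquad D\varphi=\p_u\varphi+(1-s)\varphi'.$$
Then $\n\varphi=\varphi'Sv+(D\varphi)v$ and $(D\varphi)'=(D-2)\varphi'$. Let
$$\Lambda=t^2e^{-u},\qquad w=(1-t^2)e^{-2u},\qquad E=\Lambda+w-1>0,\qquad\sigma=\tfrac12(s+w-1).$$
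Thus $D\Lambda=-\Lambda$, $Dw=-2w$, $DE=-(1+E+w)$ and $D\sigma=-2\sigma$. On a ball of radius $\rho$ with $\tanh\rho=t$, the function $u=\log(\cosh d(o,\cdot)/\cosh\rho)$ has $S=0$ and $\sigma=0$.

Define $r=1+x>0$, $\theta=1/r$, $\mu$ and $\pi$ by
\begin{equation}\label{def}
\begin{array}{llll}
\sigma=\Lambda x+\frac{t^2}2x^2,&\mu=\sigma+w(x+\frac{x^2}2),&\pi=\frac32Ex\mu&\text{if }\sigma\le0,\\[4pt]
\sigma=\Lambda x+\frac\Lambda2x^2,&\mu=\sigma+wx,&\pi=\frac43E(1-\theta)\mu&\text{if }\sigma\ge0.
\end{array}
\end{equation}
This is possible since $\sigma>t^2/2-\Lambda$. The functions $x,\sigma,\mu$ have the same sign, $|\mu|\ge|\sigma|$ and $\mu'\ge1$. Put
$$\nu=r'/r,\quad m=1-\nu s,\quad P=I-\nu\,v\otimes v,\quad\gamma=1+Dr/r,\quad\vartheta=1+\gamma'/\nu,\quad\dot\pi=r(\theta\pi)'.$$
Finally, define $\kappa,\chi,\tau$ by
$$(\theta\kappa)'=\theta(1+2m),\quad\kappa|_{\sigma=0}=0,\qquad\chi=-(D+1)\kappa,\qquad\tau=(N-1)x-k\kappa.$$
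Integration gives $\kappa=4\sigma+2(w-1)x-r\int_0^\sigma\theta\,d\sigma$, at fixed $u$. The explicit values are as follows.

If $\sigma\le0$, write $y=1-r$, $\lambda=\Lambda-t^2\in[0,E]$ and $L=(r\log r)/x\in[r,1]$. Then $Dx=-x$ and
\begin{equation}\label{I}
\begin{gathered}
1/\nu=r(t^2r+\lambda)=s+E+\lambda y,\qquad\gamma=\theta,\qquad\vartheta=1-\gamma=x/r,\\
\kappa=x\,[t^2r+2E+\lambda(2-L)],\qquad\chi=x\,[4\Lambda+4w-t^2(y+L)-\lambda(1+\log r)].
\end{gathered}
\end{equation}
If $\sigma\ge0$, write $\xi=1-\theta$. Then $Dx=-\frac{1+\theta}2x$ and
\begin{equation}\label{II}
\begin{gathered}
1/\nu=\Lambda r^2=s+E,\qquad\gamma=\tfrac12(1+\theta^2),\qquad\vartheta=1-\theta^2,\\
\kappa=x(\Lambda r+2E),\qquad\chi=(2+\theta)\mu+wx+x\xi.
\end{gathered}
\end{equation}
In both cases $E/(s+E)\le m\le1$ and $mI\le P\le I$. The functions $r,\mu,\kappa$ are locally $C^{1,1}$, and $\nu,\gamma,\chi,\pi$ are locally Lipschitz. Differentiating $\theta\chi=-(D+\gamma)(\theta\kappa)$ and using $D\theta=(1-\gamma)\theta$, we also have
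\begin{equation}\label{chi}
r(\theta\chi)'=3+4\nu(1-s)+2\vartheta\nu s-\gamma'\kappa,\qquad(D+1)\tau=(N-1)(r\gamma-1)+k\chi.
\end{equation}

Now let $\omega=e^{(k+3)u}f$ and
\begin{gather*}
X=\omega(U+\mu v),\qquad\cE=\tr(PS)-\tau,\qquad T=\theta(PS-\cE I),\\
\cJ=TX+\omega\theta(\pi\psi-\chi R),\qquad Q=\sym\p_v(U+\mu v).
\end{gather*}

\begin{prop}\label{identity}
Let $u\in C^2\cap W^{3,2}_{\rm loc}$ be negative. Then, almost everywhere,
\begin{equation}\label{id}
\div\cJ=\omega\theta\,\cI-\theta\cE\,(\div X-\gamma\<X,v\>),
\end{equation}
where
\begin{align*}
\cI&=\tr(QSPS)+\<J_{v,2\mu v+\chi\psi},S\>+S(v,\cP+\dot\pi\psi)+\mu\tr(PS)+ks\mu\chi+Z,\\
\cP&=(1-\gamma)mU-\vartheta\nu(sU-Vv+2sR)+\gamma'\kappa R+2\mu P\psi+m\,[(D+2-\gamma)\mu]\,v,\\
Z&=(N-1)(r\gamma-1)(V+\mu s)+(N+k+1)\pi+a(D+k+4-\gamma)\pi.
\end{align*}
\end{prop}

\begin{proof}
Since $\n\sigma=0$ almost everywhere on $\{\sigma=0\}$, we may compute with either branch of \eqref{def}. The field $Y=\theta v$ satisfies
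\begin{equation}\label{Y}
\n Y=\theta(PS+I+J_v-\gamma v\otimes v),\qquad\div Y=\theta(\cE+\tau+N+(k-\gamma)s).
\end{equation}
Hence
$$T=\n Y-(\div Y)I+\theta(\tau+N-1+(k-\gamma)s)I-\theta J_v+\gamma Y\otimes v.$$
Let $(\div T)_j=\n_iT^i_j$. The first two terms contribute $-(N-1+3k)Y$. By \eqref{J},
$$\div J_v=-J(\n^2u)v=-J(S)v-k(1+s)v.$$
Using $\theta(\tau+N-1)=N-1-k\theta\kappa$ and $(\theta s)'=\theta(1+m)$ for the remaining terms, we find
\begin{equation}\label{force}
r\div T=J(S)v+\nu J_vSv-((k+\gamma)m+\gamma's)Sv+[\gamma'S(v,v)+(D+1)\tau+\gamma\cE]v.
\end{equation}

We expand $\div(TX)=\tr(T\n X)+\<\div T,X\>$. The terms containing $\cE$ give the last term of \eqref{id}, and $\n X-\n^0X$ gives $\omega\theta\tr(QSPS)$. For any $W$ we have $\tr(PS\,\n^0W)=\<S,\n^0W\>-\nu S(v,\n^0_vW)$. So by Proposition \ref{field} and \eqref{force}, the other terms coming from $\omega U$ are $\omega\theta$ times
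$$S\big(v,\ (1-\gamma)mU-\vartheta\nu(sU-Vv)+(3+4\nu(1-s))R\big)+V(D+1)\tau.$$
Note that $\<J_{v,U},S\>$ has cancelled. Since
$$\omega^{-1}\n^0_e(\omega\mu v)=\mu(e+J_ve)+\<((k+2)\mu+D\mu)v+2\mu\psi,e\>v,$$
the other terms coming from $\omega\mu v$ are $\omega\theta$ times
$$\mu\tr(PS)+2\mu\<J_v,S\>+S\big(v,\ 2\mu P\psi+m[(D+2-\gamma)\mu]v\big)+\mu s(D+1)\tau.$$
Finally, by \eqref{f1}, \eqref{f3} and $\div\psi=N+k-1$,
\begin{align*}
\div(\omega\theta\chi R)&=\omega\theta\,[\,r(\theta\chi)'S(v,R)+\chi(kV-\<J_{v,\psi},S\>)\,],\\
\div(\omega\theta\pi\psi)&=\omega\theta\,[\,\dot\pi S(v,\psi)+(N+k+1)\pi+a(D+k+4-\gamma)\pi\,].
\end{align*}
Collecting these terms and using \eqref{chi}, we obtain \eqref{id}.
\end{proof}

\section{Positivity of the integrand}

This section is algebraic: $u<0$, $v$, the unit vector $\psi$ and the symmetric tensor $S$ are independent variables. Let $b=\frac13(v+2\psi)$. By \eqref{f3}, $Q=\mu_0I+Q_1+Q_2$, where
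\begin{equation}\label{Q}
\begin{gathered}
Q_1=(\psi-\tfrac v2)\otimes(\psi-\tfrac v2)+(\mu'-\tfrac14)v\otimes v,\qquad
Q_2=3J_b+\tfrac12|h|^2I-\tfrac13J_h\ge3J_b+\tfrac16|h|^2I,\\
\mu_0=\mu+\tfrac12(1-s)=\begin{cases}wr^2/2,&\sigma\le0,\\ w(r-\frac12),&\sigma\ge0.\end{cases}
\end{gathered}
\end{equation}

\begin{prop}\label{pos}
For each $u_0<0$ there is $c_0=c_0(t,u_0)>0$ such that, for $u_0\le u<0$,
$$\cI\ge\tfrac16\mu_0\tr(SPS)+c_0r\mu^2-|\mu\cE|.$$
\end{prop}

If $x=0$, then $\cI=\tr(QSPS)$ and there is nothing to prove. So let $x\ne0$. By continuity we may assume $v\ne0$ and $h\neq0$. Call $\operatorname{im}J_v$ vertical, and call the orthogonal complement of the $\mathbb F$-line through $v$ horizontal. Write
$$\hat v=v/q,\qquad\psi=\alpha\hat v+\psi_V+\psi_H,\qquad\beta=|\psi_V|,\qquad\zeta=|\psi_H|.$$
Then $a=q\alpha$, $\beta_0^2=s\beta^2=\<J_hv,v\>$, $R=s\psi_V$ and $U_V=-(1+2s)\psi_V$. Also $U_H=-(1-a)\psi_H-\beta_0I_1\psi_H$. From \eqref{RR} and the complex Cauchy-Schwarz inequality for $\psi^*h$ and $v^*h$, we get
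\begin{equation}\label{elem}
|U_H|\le|h|\zeta,\qquad|V|\le q|h|^2.
\end{equation}
Moreover $|h|^2\ge\beta^2+\zeta^2$ and $|h|^2+2\beta^2\le3+\frac32s-2\alpha_+^2$, where $\alpha_+=\max(\alpha,0)$. We decompose
\begin{gather*}
\cP=m\,[\mu(2\alpha+j_0q)+(1-\gamma)V/q]\,\hat v+p_V\psi_V+2\mu\psi_H+\Gamma U_H,\\
j_0=2-\gamma+D\mu/\mu,\qquad\Gamma=(1-\gamma)m-\vartheta(1-m),\\
p_V=2\mu+\vartheta(1-m)-(1-\gamma)m(1+2s)+\gamma'\kappa s.
\end{gather*}
Let $c=\frac32$ if $\sigma<0$ and $c=\frac43$ if $\sigma>0$. Define $\varpi$ and $j$ by $\dot\pi=2cm\mu\varpi$ and $j=j_0+c\varpi$. We first complete the squares in $S$.

\begin{prop}\label{square}
For any splitting $p_V=p_1+p_2$,
$$\cI\ge\mu_0\tr(SPS)+\mu\tr(PS)+Z+ks\big(\mu^2-\tfrac14(4\mu-\chi)^2\big)-C_1-C_2,$$
where
\begin{align*}
C_1&=c^2ms\varpi^2\mu^2+\frac{4\mu^2\zeta^2+p_1^2\beta^2+m\mu^2(2\alpha+jq)^2}{4\mu'-1},\\
C_2&=\tfrac s4\Gamma^2(3\zeta^2+\beta^2)+\tfrac{ms}2(1-\gamma)^2(3+\tfrac32s-2\alpha_+^2)+s|p_2|\big(|4\mu-\chi|+\tfrac32|p_2|\big).
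\end{align*}
If $p_2=0$, one may add to the right-hand side the term
$$G=\frac{ks\,[4\mu(1-a)+(\chi-2\mu)(s-1)]^2}{4|h|^2(s+2a+3)}.$$
\end{prop}

\begin{proof}
Use an orthonormal basis consisting of $\hat v$, the $I_l\hat v$ and horizontal vectors. Then
$$\tr(QSPS)=m\,Q(S\hat v,S\hat v)+\sum_{e\perp v}Q(Se,Se),$$
and we treat the vectors $Se$ as independent. We repeatedly use $Az^2+Bz\ge-B^2/(4A)$. The operator $\frac12|h|^2I-\frac13J_h$ has eigenvalues $|h|^2/6$ on $\operatorname{im}J_h$ and $|h|^2/2$ on its orthogonal complement. So
\begin{equation}\label{inv}
\<Q_2^{-1}v,v\>\le2s(|h|^2+2\beta^2)/|h|^4.
\end{equation}

The vector $mS\hat v$ is paired with
$$2c\mu\varpi q(\psi-\tfrac v2)+\mu(2\alpha+jq)v+(1-\gamma)(V/q)v.$$
We absorb the first two terms in $Q_1$, and the third in $Q_2$ by \eqref{elem} and \eqref{inv}. This gives the terms of $C_1,C_2$ with an explicit factor $m$.

For horizontal $e$, the vector $Se$ is paired with $\<2\mu\psi_H+\Gamma U_H,e\>v$. We absorb the first part in $Q_1$ and the second in $Q_2$. The total loss from the second part is at most
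$$\tfrac s2\Gamma^2\zeta^2\Big(1+\frac{2\beta^2}{\beta^2+\zeta^2}\Big)\le\tfrac s4\Gamma^2(3\zeta^2+\beta^2).$$

For $e=I_l\hat v$, the vector $Se$ is paired with
$$q(2\mu+\chi)I_lb+\tfrac q3(4\mu-\chi)I_lh+(p_1+p_2)\<\psi,e\>v.$$
We absorb the first term in $3J_b\ge3I_lb\otimes I_lb$, the $p_1$ term in $Q_1$, and the other two together in $\frac16|h|^2I$. When $p_2=0$, the loss in $Q_2$, summed over $l$, is
$$\tfrac{ks}4\big[\tfrac13(2\mu+\chi)^2+\tfrac23(4\mu-\chi)^2\big]=ks\big[\mu\chi-\mu^2+\tfrac14(4\mu-\chi)^2\big].$$
The $p_2$ term occurs only for $l=1$. Since $|\<I_1h,v\>|=q\beta$ and $\beta\le|h|$, it adds at most the last term of $C_2$.

If $p_2=0$, we can move a multiple $\delta qI_lb$ from the first term to the second. The bracket on the left becomes
$$\tfrac13(2\mu+\chi-\delta)^2+6|h|^{-2}\big|\tfrac13(4\mu-\chi)h+\delta b\big|^2.$$
Here $3\<h,b\>=s+a-2$ and $\frac13|h|^2+6|b|^2=s+2a+3$. Minimizing over $\delta$ reduces the loss by $G$.
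\end{proof}

\noindent{\bf Proof of Proposition \ref{pos} for $\sigma<0$.}
Here $w<1$. Put $z=q/r$ and
$$A=\mu/x=\lambda+\tfrac{1+r}2(t^2+w),\qquad\text{so that}\qquad\tfrac{1+r}2(1+E)\le A\le1+E.$$

\emph{Step 1: elementary bounds.} By \eqref{def},
$$0\le s=(1-w)r^2-\lambda y^2-E(1-r^2)=t^2r^2-E-\lambda(1-2r).$$
Therefore
\begin{equation}\label{b1}
z^2\le1-w\le t^2,\qquad E(1-r^2)\le r^2,\qquad2\lambda y\le t^2r^2,\qquad\lambda\le\Lambda r^2.
\end{equation}
It follows that $1/(\nu r^2)=\Lambda+\lambda y/r\le\Lambda(1+ry)$. As $ms=m(1-m)/\nu$, we get
\begin{equation}\label{b2}
ms/r\le A/4,\qquad mz^2\le\tfrac14(1+E)(1+ry)\le\tfrac5{16}(1+E).
\end{equation}
We have $\p_x\mu=\lambda+(t^2+w)r\in[rA,A]$, $\mu'=1+wr^2\nu$ and $D\mu=-2\mu-wrx$. Hence
$$\varpi=\frac E{E+\lambda y}\cdot\frac{1+r\p_x\mu/A}2,\qquad r^2\le\frac{1+r^2}{2(2-r)}\le\varpi\le\frac E{E+\lambda y},\qquad j=\frac32\varpi-\frac1r-\frac{wr}A.$$
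Since $wr/A\le2r/(1+r)\le\sqrt r$ and $r^{3/2}-\frac32r^3\le\frac16$, we obtain $|rj|\le\frac76$.

\emph{Step 2: the terms without $S$.} By \eqref{I},
$$\frac{\mu\tau+Z}{x^2A}\ge N-1-kr-\tfrac32(1+w)a+E\Big[\tfrac32(N+k+1)-k(3+y)+\tfrac32a\Big(k-\frac1r-\frac{wr}A\Big)\Big].$$
Recall that $|a|\le r$, $k\ge3$ and $N\ge2k+2$. For $a\le0$ the bracket is at least $\frac12(k+9-r(k-3))\ge6$. For $a\ge0$ it is at least $6+3r-\frac32(1-2r)_+$. This is less than $6$ only if $r<\frac14$, and then $E\le\frac1{15}$. Thus
\begin{equation}\label{z1}
(\mu\tau+Z)/x^2\ge A\,(3.9+ky+6E-3a_+).
\end{equation}

\emph{Step 3: the term $C_1$.} Choose $p_2=xy(1-2m)/r$. Then
$$p_1/x=2A+(1-m)(1-t^2)-m-\tfrac1r\big[2ms+(1-m)(2E+\lambda(2-L))\big].$$
The bracket lies in $[0,5ms]$, because $(1-m)(E+\lambda y)=ms$. By \eqref{b2} and $A\ge\frac12$, we get $|p_1/x|\le2A+1-t^2$. So by the Cauchy-Schwarz inequality,
$$\frac{(p_1/x)^2}{3+4wr^2\nu}\le\frac43A^2+\frac{(1-t^2)^2}{4wr^2\nu}\le\frac43A^2+\frac12.$$
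Next, $Ams\varpi\le(1+E)sE/(s+E)\le E$. By \eqref{b2} and $mz^2\le1$,
$$4(1-\alpha^2)+m(2\alpha+jq)^2\le\big(2+\tfrac76\sqrt m\,z\big)^2\le K:=7.05+\min(3,1.75E).$$
Therefore
\begin{equation}\label{z2}
C_1/x^2\le\tfrac94AE+\tfrac13KA^2+\tfrac12\beta^2.
\end{equation}

\emph{Step 4: the term $C_2$.} We have $s\Gamma^2\le x^2$. By \eqref{b2} and $(1+ry)(2+r^2)\le2(1+r)$, the second term of $C_2/x^2$ is at most $\frac34A-\frac14\alpha_+^2$. Put
$$\Delta=(4\mu-\chi)/x=t^2(L-y)-2yw+\lambda(1+\log r).$$
By \eqref{b1}, $\lambda\log(1/r)\le\lambda y/r\le t^2r$. So $-y(t^2+2w)\le\Delta\le A$. Since $(1-w)(1+2w)^2\le2$, also $z\Delta\ge-\sqrt2\,y$. We claim that the last term of $C_2/x^2$ satisfies
$$z^2\big(ry|\Delta|+\tfrac32y^2\big)\le kyA+\tfrac k4s(A^2-\Delta^2).$$
If $\Delta\ge0$, this follows from $(3-r)A\ge\frac32$. If $\Delta<0$, it follows from
$$y\big(\tfrac k2r^2+\sqrt2\,r+\tfrac32\big)\le\tfrac k2(1-r^3)\le kA.$$

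\emph{Step 5.} We combine Proposition \ref{square}, \eqref{z1}, \eqref{z2} and Step 4, and use $\frac34ksA^2-3Aa_+\ge-\alpha_+^2$. This gives
$$\cI-\mu_0\tr(SPS)-\mu\cE\ge x^2A\Big[3.15+3.75E-\Big(\frac{KA}3+\frac3{4A}\Big)\Big].$$
On $[\frac12(1+E),1+E]$, the convex function of $A$ in parentheses is largest at $A=1+E$. There it is at most
$$3.1+3.35E+\min(1,0.59E)-\frac{0.75E}{1+E}\le3.1+3.75E,$$
as one sees by considering $E\le2.5$ and $E\ge2.5$. So the lower bound is at least $x^2A/20=\mu^2/(20A)$. Since $r\le1$ and $A$ is bounded for $u\ge u_0$, the assertion follows.\qed

\medskip
\noindent{\bf Proof of Proposition \ref{pos} for $\sigma>0$.}
We take $p_2=0$ and divide all terms of Proposition \ref{square} by $\xi\mu$. Now $m=E/(s+E)$ and $\mu'=1+\theta w/\Lambda$, and we put
$$A=\mu/\xi=r\big(1+E+\tfrac12\Lambda x\big)=\tfrac{1+\theta}2(s+E)+wr\le(s+E)\mu'.$$
From \eqref{def} and \eqref{II},
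$$\varpi=\theta+\frac{\xi(s+E)}{4A}\in\Big[\theta,\frac{1+\theta}2\Big],\qquad j=\frac43\varpi-\gamma-\frac{(1+\theta)wx}{2\mu}\in[-1,1].$$
Let $\ell=(1-s)_+$.

\emph{Step 1: the positive terms.} The number $\eta=\chi/\mu-2$ lies in $[\theta,2]$, and $A\eta=r+E+\frac12\Lambda x+wr$. Hence
\begin{equation}\label{y1}
\frac{ks}{\xi\mu}\big(\mu^2-\tfrac14(4\mu-\chi)^2\big)=ksA\eta\big(1-\tfrac\eta4\big)\ge\tfrac34ksA\min(1,\eta)\ge\tfrac34ks\big(r+\tfrac{r+1}2E\big).
\end{equation}
If $a\le0$, then $4(1-a)+\eta(s-1)\ge4|a|+\theta\min(s+3,2s+2)$. Also $|h|^2(s+2a+3)\le(s+2)^2$ and $\theta A\ge E$. By the AM-GM inequality,
\begin{equation}\label{y2}
\frac G{\xi\mu}\ge4k|a|E\,\frac{s\min(s+3,2s+2)}{(s+2)^2}\ge\tfrac{16}9k|a|(1-\ell)E\qquad(a\le0).
\end{equation}
By \eqref{RR}, $V\ge-\alpha^2/4$ if $s\le1$. If $s>1$, then $V\ge-q(q-1)^2$ and $\mu\ge(s-1)/2$, so $V/\mu\ge-(6-4\sqrt2)s$. As $\mu\ge x$ and $r\gamma-1=x\xi/2$, in both cases
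\begin{equation}\label{y3}
(r\gamma-1)(V+\mu s)/(\xi\mu)\ge0.32\,xs-\alpha^2/8.
\end{equation}

\emph{Step 2: the terms $C_1,C_2$.} We have $msA=r[Es(1+\frac12\theta\xi)+ms(1-s)]$ and $ms\le\min(s,E)$. Together with $\varpi\le\frac{1+\theta}2$, this gives
$$ms\varpi^2A\le\tfrac{r+1}2Es+\ell E+\tfrac12\ell xs.$$
Next, $p_V=2\mu+\xi\upsilon$, where
$$\upsilon=(1-m)(1+\theta-\Lambda)-\tfrac{1+\theta}2m-(1+3\theta)ms.$$
Each of these three terms is at least $-A$. Since $\Lambda+w\ge1$, we have $1+\theta-\Lambda\le\mu'$, so $\upsilon_+\le(1-m)\min(2,\mu')$. Hence
$$\frac{p_V^2-4\mu^2}{\xi\mu(4\mu'-1)}\le\frac{4\upsilon_++\upsilon_+^2}{3\mu'}\le2(1-m).$$
When $p_V^2$ is replaced by $4\mu^2$, the fraction in $C_1/(\xi\mu)$ is at most
$$\tfrac13(s+E)\big[4(1-\alpha^2)+m(2\alpha+jq)^2\big]\le\tfrac43(s+E-a^2+Eja)+\tfrac13Es.$$
Finally $|\Gamma|\le\vartheta=2(1-\gamma)$ and $s\vartheta^2/(\xi\mu)\le4(1-m)$. Therefore
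$$2(1-m)\beta^2+\frac{C_2}{\xi\mu}\le3(1-m)(1-\alpha^2)+\tfrac12m(1-m)(3+\tfrac32s)\le3-\tfrac32\alpha^2+\tfrac3{16}s.$$

\emph{Step 3: the terms containing $a$.} The last term of $Z/(\xi\mu)$ and the terms containing $a$ in Step 2 contribute together
$$\tfrac43a^2+\tfrac43a\,[E(k+i)-1-w],\qquad i=1-\tfrac12(\theta+\theta^2)-\tfrac43\varpi\in[-\tfrac43,1].$$
If $a\ge0$, this is at least $\frac43(a^2-2a)\ge-\frac43$, since $w\le1+E$. If $a\le0$, it is at least $-\frac{16}9k|a|E$, and we add \eqref{y2}. With \eqref{y1}, \eqref{y3} and Step 2, we arrive at
\begin{equation}\label{y4}
\cI\ge\mu_0\tr(SPS)+\mu\tr(PS)+\xi\mu F_0,
\end{equation}
where
\begin{align*}
F_0={}&(N-1)\big(0.32\,xs-\tfrac18\alpha^2\big)+\tfrac43(N+k)E+\big(\tfrac34kr-\tfrac{73}{48}\big)s-\tfrac{13}3+\tfrac32\alpha^2\\
&+\big[\big(\tfrac34k-\tfrac{16}9\big)\tfrac{r+1}2-\tfrac13\big]Es-\tfrac{16}9\ell(1+kq)E-\tfrac89\ell xs.
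\end{align*}
We shall deduce that $\cI\ge\frac16\mu_0\tr(SPS)+\xi\mu F-|\mu\cE|$, where
\begin{equation}\label{goal}
F\ge0.02,\qquad\text{and}\qquad F\ge0.2\,xs\quad\text{if }x,s\ge1.
\end{equation}
This proves the proposition. Indeed $r\mu^2=\xi\mu\,rA$. For $u\ge u_0$, the quantity $rA$ is bounded if $x\le1$ or $s\le1$, and is $O(xs)$ otherwise.

\emph{Step 4: the case $w\ge2$.} Here $E\ge1$, $\Lambda\le E-1$ and $\Lambda x=\theta\xi(s+E)\le\frac14E+xs$. So
$$A/\mu_0\le\Lambda(r+1)/w+2\le\tfrac{17}8E+\tfrac12xs.$$
Since $\tr(SPS)\ge(\tr PS)^2/N$,
$$\tfrac56\mu_0\tr(SPS)+\mu\tr(PS)\ge-\frac{3N\mu^2}{10\mu_0}\ge-\xi\mu\big(\tfrac23NE+\tfrac3{20}Nxs\big).$$
Using $\ell q\le0.39$ in $F_0$, we can take
$$F=\big(\tfrac23N+0.64k-1.78\big)E-\tfrac18(N-1)-\tfrac{13}3+2xs\ge0.2+2xs.$$

\emph{Step 5: the case $w\le2$.} Here we take $F=F_0+\tau/\xi$, where $\tau/\xi=(N-1)r-k(s+E+2rE)$. This expression increases with $N$, so we may put $N=2k+2$. Let $\Theta=(E-1)_+x$. For $k=3$ and $k=7$ respectively,
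\begin{align*}
F&\ge\tfrac83-6\Theta+5.66E-(2.28-4.49x+\tfrac89\ell x)s+(0.13+0.23x)Es-\tfrac{16}9\ell(1+3q)E,\\
F&\ge10-14\Theta+9.66E-(3.28-10x+\tfrac89\ell x)s+(3.13+1.73x)Es-\tfrac{16}9\ell(1+7q)E.
\end{align*}
Note that $E-1\le\Lambda\le E+1$ and $s=\Lambda r^2-E$. There are four cases.

(i) $s\le1$. If $E\ge1$, then $\Theta\le\sqrt{E^2-1}-E+1$. So for all $E$ we have $\Theta\le\frac38E+0.06$ and $\Theta\le\frac14(E+1)$. Use the first bound for $k=3$ and the second for $k=7$. As $\ell(1+3q)\le1.88$ and $\ell(1+7q)\le3.4$, we get $F\ge0.02$.

(ii) $s\ge1$, $x\le\frac23$. We use $s\le r^2+E(r^2-1)$. It gives $(2.28-4.49x)s\le2.3+0.8E$ and $(3.28-10x)s\le3.3+0.8E$. As $\Theta\le\frac23E$, we get $F\ge0.3$.

(iii) $s\ge1$, $\frac23\le x\le1$. The coefficient of $s$ is positive. Since $\Theta\le xE$, the terms in $E$ and $Es$ dominate the term in $\Theta$. So $F\ge\frac83$.

(iv) $s\ge1$, $x\ge1$. Then $\Theta\le\Lambda x=(s+w-1)/(r+1)\le\frac13(s+1)$. So $F\ge\frac23+0.2\,xs$.

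This proves \eqref{goal}.\qed

\section{The boundary value problem}

We would like to solve $\cE=0$ in $\O$ with $u=0$ on $\Sigma$. This equation degenerates on $\Sigma$, so for small $\varepsilon,\delta>0$ we consider instead
\begin{equation}\label{bvp}
\begin{cases}
\mathcal Lu:=\theta\cE+\varepsilon(\div X-\gamma\<X,v\>)=0&\text{in }\O,\\
u=-\delta&\text{on }\Sigma.
\end{cases}
\end{equation}

We use the following standard result in global coordinates on $M$. Consider $\div\mathbf A(p,u,\n u)+\mathbf B(p,u,\n u)=0$ in a smooth bounded domain, with $\mathbf A$ locally $C^{1,1}$, $\mathbf B$ locally Lipschitz, and
\begin{equation}\label{growth}
\begin{gathered}
\sym\p_v\mathbf A\ge C^{-1}(1+q)^2I,\qquad|\mathbf B|\le C(1+q)^4,\\
|\mathbf A|+|\p_{p,u}\mathbf A|+(1+q)|\p_v\mathbf A|\le C(1+q)^3.
\end{gathered}
\end{equation}
Let $\underline u\le\bar u$ be a smooth subsolution and a smooth supersolution, and let the constant boundary datum lie between their boundary values. Then there is a weak solution with $\underline u\le u\le\bar u$ \cite{BMP}, and it belongs to $C^{1,\alpha}(\bar\O)$ for some exponent $\alpha>0$ \cite{Li}. By linear theory \cite{GT}, $u\in C^2(\bar\O)\cap W^{3,2}(\O)$. The conditions \eqref{growth} are needed only for $\min\underline u\le u\le\max\bar u$.

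\begin{prop}\label{exist}
There is $u_0<0$ with the following property. For each $\varepsilon\in(0,1]$ there are $c_1,c_2>0$ such that, for all small $\delta>0$, problem \eqref{bvp} has a solution $u\in C^2(\bar\O)\cap W^{3,2}(\O)$ with
$$u_0\le u\le-\delta-c_1d(\cdot,\Sigma)\ \text{ in }\O,\qquad c_1\le q\le c_2\ \text{ on }\Sigma.$$
\end{prop}

\begin{proof}
By \eqref{Y},
$$\mathcal Lu=\div(Y+\varepsilon X)-\theta(\tau+N+(k-\gamma)s)-\varepsilon\gamma\<X,v\>.$$
Here $\sym\p_v(Y+\varepsilon X)=\theta P+\varepsilon\omega Q$, and $Q\ge(\mu_0+\frac16|h|^2)I$. So \eqref{growth} holds for $u$ in any compact subinterval of $(-\infty,0)$.

For a very negative constant $u_0$ we have $S=-I$, and by \eqref{II},
$$\mathcal Lu_0=-N\theta-(N-1)\xi+k\xi(\Lambda r+2E)-\varepsilon(N+k+1)\omega.$$
This tends to $+\infty$ as $u_0\to-\infty$. We fix $u_0$ so that it is a subsolution for all $\varepsilon\le1$.

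Let $d=d(\cdot,\Sigma)$ and let $H_d$ be the mean curvature of its level sets. Choose $d_0$ so small that $d$ is smooth and $0<H_d\le H+\varepsilon\min_{\bar\O}f$ on $\{d\le d_0\}$. Let $\phi$ be smooth and nondecreasing, with $\phi(d)=d$ near $0$ and $\phi$ constant for $d\ge d_0/2$. Put $\bar u=-\delta-\eta\phi(d)$. As $(\delta,\eta)\to0$, we have $\sigma<0$ and $r\to0$ uniformly for this function, and eventually
$$\tr(PS)\le qH_d-(N-1),$$
where $qH_d=0$ for $d\ge d_0$. By \eqref{I} and \eqref{b1}, $\kappa\le t^2rx$ and $q\le tr$. With \eqref{H} this gives
$$\theta\cE\le\theta qH_d-(N-1)+kt^2(r-1)\le\varepsilon\min f+kr.$$
On the other hand, $\mu,\mu',D\mu$ stay bounded, so $X\to-f\psi$ and $\div X\to-(N+k+1)f$ uniformly. Also $\gamma q\le1$. Thus $\mathcal L\bar u<0$ for some fixed small $\eta$ and all small $\delta$.

We obtain a solution between $u_0$ and $\bar u$. This gives the bounds for $u$ and the lower bound for $q$ on $\Sigma$. For $q\ge1$, the constant in \eqref{growth} is uniform in $u\in[u_0,0)$. Hence the usual logarithmic barrier \cite[\S14.1]{GT} bounds $q$ on $\Sigma$ independently of $\delta$.
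\end{proof}

The next proposition shows that the flux of $\cJ$ through a CMC boundary vanishes in the limit.

\begin{prop}\label{flux}
For fixed $\varepsilon$, these solutions satisfy $\int_\Sigma\<\cJ,\mathbf n\>\,dA=O(\delta)$.
\end{prop}

\begin{proof}
On $\Sigma$ we have $v=q\mathbf n$, $R\perp\mathbf n$ and
$$\tr(PS)=mS(\mathbf n,\mathbf n)+qH-(N-1)-ks.$$
Also $S(\mathbf n,e)=e(q)$ for tangent vectors $e$. Therefore
$$\<\cJ,\mathbf n\>=\theta m\<\n^\Sigma q,X\>+\theta(\tau-qH+N-1+ks)\<X,\mathbf n\>+\omega\theta\pi\<\psi,\mathbf n\>.$$
For $c_1\le q\le c_2$, the coefficients are Lipschitz in $u$ up to $u=0$. At $u=0$ we have $E=m=\pi=0$, $q=tr$ and $\kappa=t^2rx$. There \eqref{H} gives
$$\tau=(N-1)x-kt^2rx=qH-(N-1)-ks.$$
So the last two terms are $O(\delta)$.

For the first term, consider the tangent field $\Xi(p,q)=\int_{c_1}^q(\theta mX^T)(p,-\delta,\tilde q\mathbf n)\,d\tilde q$, where $X^T$ is the tangential part of $X$. The first term equals
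$$\div_\Sigma[\Xi(p,q(p))]-(\div_\Sigma\Xi)(p,q(p)),$$
where the last divergence is taken at fixed $q$. The first of these integrates to zero, and the second is $O(\delta)$ because $m=O(\delta)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Take $u_0$ from Proposition \ref{exist} and $c_0$ from Proposition \ref{pos}. Fix $\varepsilon\le1$ with $\varepsilon\max_{\bar\O}f\le2c_0$, and let $u_\delta$ be the solutions of \eqref{bvp}. By Propositions \ref{identity} and \ref{pos}, and since $\omega\le f$,
$$\div\cJ=\omega\theta\,\cI+\frac{(\theta\cE)^2}\varepsilon\ge\frac{\omega\theta\mu_0}6\tr(SPS)+\frac{c_0}2\omega\mu^2.$$
We integrate and use Proposition \ref{flux} and $|\mu|\ge|\sigma|$ to get
$$\int_\O\big(\theta\mu_0\tr(SPS)+\sigma^2\big)\,dV=O(\delta).$$
In particular $u_\delta+\delta$ is bounded in $W_0^{1,4}(\O)$.

On a compact subset of $\O$, the $u_\delta$ stay away from $0$. So there $E$ and, by \eqref{b1} and \eqref{Q}, $\theta\mu_0$ have positive lower bounds. Since $P\ge\frac E{s+E}I$, we get $|S|^2/(1+s)\to0$ in $L^1_{\rm loc}$, and hence $S\to0$ in $L^1_{\rm loc}$. Thus $u_\delta$ is bounded in $W^{2,1}_{\rm loc}$, and a subsequence converges in $W^{1,2}(\O)$ to a function $u\in W_0^{1,4}(\O)$ with
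$$u<0,\qquad\sigma=0,\qquad\n^2u=I+J_v-v\otimes v\qquad\text{in }\O.$$
Since $\sigma=0$, we have $|\n u|<1$. So $u$ is Lipschitz and vanishes on $\Sigma$, and the last equation shows that it is smooth in $\O$.

Let $o\in\O$ be a minimum point of $u$. Along a unit speed geodesic from $o$ with tangent $e$, the field $v$ solves
$$\n_ev=e+J_ve-\<v,e\>v,\qquad v(o)=0.$$
By uniqueness, $v=(\tanh\rho)e$ at distance $\rho$. So $u=u(o)+\log\cosh\rho$ until the geodesic first meets $\Sigma$. This happens at the same distance in every direction, namely when $\log\cosh\rho=-u(o)$. Thus $\Sigma$ contains a geodesic sphere. As $\Sigma$ is connected, it equals this sphere.\qed

\begin{thebibliography}{99}

\bibitem{Al} A. D. Alexandrov, A characteristic property of spheres, Ann. Mat. Pura Appl. 58 (1962), 303--315.

\bibitem{BLP} R. G. Bettiol, E. A. Lauret and P. Piccione, Full Laplace spectrum of distance spheres in symmetric spaces of rank one, arXiv:2012.02349.

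\bibitem{BMP} L. Boccardo, F. Murat and J.-P. Puel, R\'esultats d'existence pour certains probl\`emes elliptiques quasilin\'eaires, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 11 (1984), 213--235.

\bibitem{Br} S. Brendle, Constant mean curvature surfaces in warped product manifolds, Publ. Math. IH\'ES 117 (2013), 247--269.

\bibitem{DDS} J. C. D\'iaz-Ramos, M. Dom\'inguez-V\'azquez and V. Sanmart\'in-L\'opez, Submanifold geometry in symmetric spaces of noncompact type, arXiv:1901.04552.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic partial differential equations of second order, 2nd ed., Springer, 1983.

\bibitem{GX} J. Guo and C. Xia, A partially overdetermined problem in a half ball, Calc. Var. Partial Differential Equations 58 (2019).

\bibitem{JL} D. Jerison and J. M. Lee, Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem, J. Amer. Math. Soc. 1 (1988), 1--13.

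\bibitem{Ka} D. Kalaj, The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type, arXiv:2607.20055.

\bibitem{Li} G. M. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, Nonlinear Anal. 12 (1988), 1203--1219.

\bibitem{Mi} V. Miquel, Compact Hopf hypersurfaces of constant mean curvature in complex space forms, Ann. Global Anal. Geom. 12 (1994), 211--218.

\bibitem{MR} S. Montiel and A. Ros, Compact hypersurfaces: the Alexandrov theorem for higher order mean curvatures, in: Differential geometry, Pitman Monogr. Surveys Pure Appl. Math. 52, 1991, 279--296.

\bibitem{Mo} G. D. Mostow, Strong rigidity of locally symmetric spaces, Ann. of Math. Studies 78, Princeton University Press, 1973.

\bibitem{QX} G. Qiu and C. Xia, A generalization of Reilly's formula and its applications to a new Heintze-Karcher type inequality, Int. Math. Res. Not. (2015), 7608--7619.

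\bibitem{Re} R. C. Reilly, Applications of the Hessian operator in a Riemannian manifold, Indiana Univ. Math. J. 26 (1977), 459--472.

\bibitem{Se} J. Serrin, A symmetry problem in potential theory, Arch. Rational Mech. Anal. 43 (1971), 304--318.

\bibitem{Wa} X. Wang, An integral formula in K\"ahler geometry with applications, arXiv:1408.2624.

\bibitem{We} H. F. Weinberger, Remark on the preceding paper of Serrin, Arch. Rational Mech. Anal. 43 (1971), 319--320.

\end{thebibliography}

\end{document}
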